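\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem*{mainthm}{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\hZ}{\widehat{Z}}

\title{On suspensions over free groups, and simultaneous conjugacy in $\Out(F_n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

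\begin{document}
\maketitle

\begin{abstract}
We prove that the simultaneous conjugacy problem is decidable in $\Out(F_n)$ and in $\Aut(F_n)$, for arbitrary finite tuples of automorphisms. We study the isomorphisms between the suspensions of two tuples, and reduce their existence to an equivariant Whitehead problem for fixed subgroups, coupled with linear Diophantine equations.
\end{abstract}

\subsection*{Introduction}

Let $F$ be a free group of finite rank. An $r$-tuple of elements of $\Out(F)$ defines an extension
$$1\to F\to G\to Q\to 1,$$
where $Q$ is free of rank $r$. Extending the terminology of Dahmani \cite{D}, we call $G$ a \emph{suspension over $Q$}, with \emph{fiber} $F$. Two tuples are simultaneously conjugate exactly when some isomorphism between their suspensions induces the identity on $Q$. We show that this can be decided.

\begin{mainthm}
There is an algorithm that, given a free group $F$ of finite rank and two tuples $(\phi_1,\dots,\phi_r)$ and $(\psi_1,\dots,\psi_r)$ in $\Out(F)$, decides whether some $\theta\in\Out(F)$ satisfies $\theta\phi_i\theta^{-1}=\psi_i$ for all $i$. The same holds in $\Aut(F)$.
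\end{mainthm}

In other words, one can decide whether two outer actions of a finitely generated group on $F$ are equivalent. The corresponding statement for $GL(n,\bbZ)$ is part of the work of Grunewald and Segal \cite{GS}.

Earlier work on $\Out(F)$ mostly concerns the case $r=1$, for which a solution was announced by Lustig \cite{Lu}. Fully irreducible automorphisms were treated by Sela \cite{Sel} and Los \cite{Los}, and linearly growing ones in \cite{CL,KLV}. Dahmani \cite{D} used suspensions to treat atoroidal automorphisms, and some relatively hyperbolic ones. Dahmani and Touikan developed this into a reduction to problems on polynomially growing automorphisms \cite{DT1}, which has been applied in \cite{DT2,DFMT,Ba}. Feighn and Handel solved the unipotent polynomially growing case \cite{FHupg}. Finiteness properties of centralizers are studied in \cite{AGHW}. For tuples, the classical cases are those of inner automorphisms (Whitehead's algorithm) and of finite groups \cite{KLV}.

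The problem for tuples does not formally reduce to the case $r=1$. After conjugating $\phi_1$ to $\psi_1$, one faces an orbit problem for a centralizer, and orbit problems for finitely generated subgroups of $\Aut(F)$ can be undecidable \cite{BMV}. Nor can one start, as in \cite{D}, by comparing the suspensions as abstract groups, since the isomorphism problem for free-by-free groups is undecidable \cite{Mi}.

We therefore keep $Q$ in the picture, and use sections $Q\to G$ as base points. They turn $F$ into a groupoid on which $Q$ acts. We show that, after adding base points and passing to a finite index subgroup of $Q$, this groupoid is generated by two kinds of arrows. Those of the first kind are fixed by $Q$. For those of the second kind, the image under a conjugator is known up to finitely many choices and one integer parameter. The conditions for these data to define a conjugator form a Whitehead problem on the fixed arrows, together with linear equations on the parameters.

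This description is obtained by induction on the rank. If $Q$ preserves a free splitting of $F$, we cut $G$ along a canonical tree (Section \ref{sec;split}). Otherwise $Q$ contains an element $\phi$ that is fully irreducible relative to an invariant free factor system (Section \ref{sec;nosplit}). The two limit trees of $\phi$ determine a conjugator, away from the factors, up to finitely many choices and a power $\phi^m$. Either we can bound $m$, or $Q$ virtually preserves both trees, and $m$ is passed to the factors as a parameter. The finite quotients of $Q$ neglected along the way are restored in Section \ref{sec;conj}. We make no claim about complexity.

Several ideas are borrowed. Reducing a conjugacy problem to a Whitehead problem and twist parameters goes back to \cite{CL,KLV}, and is central in \cite{FHupg}. Linear Diophantine equations play a similar role in \cite{D}. The canonical tree is a tree of cylinders \cite{GL}, which Guirardel and Horbez constructed in this context \cite{GH2}; we need to compute it. Lemma \ref{lem;axial} is inspired by the description of stabilizers of trees due to Guirardel and Levitt, as used in \cite{BGH}. Our main tools are the subgroup theory of Handel and Mosher \cite{HM}, the algorithmic train tracks of \cite{FHalg}, and the equivariant Whitehead algorithm of \cite{BFHw}.

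\section{Preliminary on suspensions and their groupoids}

\subsection{Sections, points and arrows}

Throughout, $Q$ and all fibers are free groups of finite rank. Isomorphisms of suspensions are required to induce the identity on $Q$. To \emph{shrink} $Q$ is to replace it by a finite index subgroup, and $G$ by the preimage of that subgroup.

A \emph{section} is a homomorphism $s:Q\to G$ that splits the extension. The fiber acts simply transitively on $G/s(Q)$. A \emph{pointed} suspension is equipped with a finite disjoint union $X$ of $G$-sets of this form. Elements of $X$ are \emph{points}, and $F$-orbits in $X$ are \emph{base points}. The stabilizer of a point $x$ is the image of a section, denoted by $s_x$.

The groupoid $\cG$ of a pointed suspension has the base points as objects. Its arrows are the $F$-orbits $[x,y]$ of pairs of points, with $[x,y][y,z]=[x,z]$. The group $Q=G/F$ acts on $\cG$, fixing the objects:
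$$q\,[x,y]=[x,s_x(q)y].$$
A \emph{$Q$-groupoid} is a finite disjoint union of such groupoids.

We always compare two groupoids $\cG,\cG'$ with the same objects, and isomorphisms between them are the identity on objects. In the connected case, a $Q$-equivariant isomorphism is the same thing as an isomorphism of suspensions $\theta:G\to G'$ together with a compatible bijection $X\to X'$, up to the action of $F'$. If $\theta$ sends a section $s$ to $s'$, we may add new base points containing points $e,e'$ with these sections, and extend $\theta$ by $\theta(e)=e'$.

\subsection{Fixed arrows}

The arrows fixed by $Q$ form a subgroupoid $\Fix\cG$. They are the $[x,y]$ with $s_x=s_y$. The vertex group of $\Fix\cG$ at $x$ is the centralizer $\Fix(s_x)$ of $s_x(Q)$ in $F$.

\begin{lemma}
The groupoid $\Fix\cG$ is finitely generated and computable.
\end{lemma}

\begin{proof}
For $q$ in a basis of $Q$, the set of elements of $F$ conjugating $s_y(q)$ to $s_x(q)$ is empty, or is a coset of the fixed subgroup of an automorphism. It can be computed, because twisted conjugacy is decidable \cite{BMMV} and fixed subgroups are computable \cite{BM}. It remains to intersect finitely many cosets of finitely generated subgroups.
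\end{proof}

A suspension is \emph{neat} if $Q$ acts trivially on $H_1(F,\bbZ/3)$. This can be arranged by shrinking $Q$.

\begin{lemma}\label{lem;roots}
In a neat suspension, if $g,h\in G$ have the same image in $Q$, and $g^j=h^j$ for some $j\geq1$, then $g=h$. In particular, an arrow fixed by a non-trivial power of $q\in Q$ is fixed by $q$, and shrinking $Q$ does not change $\Fix\cG$.
\end{lemma}

\begin{proof}
The element $u=gh^{-1}$ of $F$ commutes with $h^j$. Let $h$ act on $F*\langle z\rangle$, fixing $z$. An automorphism that is trivial on homology modulo $3$ fixes its periodic conjugacy classes \cite[Part II, Thm.~4.1]{HM}. So $h$ fixes the class of $uz$, that is, $h$ commutes with $u$. Then $g^j=u^jh^j$, and $u=1$.
\end{proof}

\begin{lemma}\label{lem;halforbit}
Let $\tau,k\in G$, let $g\in F$, and put $g_j=\tau^jg\tau^{-j}$. If $k$ commutes with $g_j$ for all large $j$, then it does so for all $j\in\bbZ$. One can decide whether this happens.
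\end{lemma}

\begin{proof}
Let $U_i$ be the centralizer in $F$ of the centralizer in $G$ of $\{g_j,\ j\geq i\}$. It is the fixed subgroup of a family of automorphisms, so its rank is at most that of $F$ \cite{DV}. We have $U_i\subset U_{i-1}=\tau^{-1}U_i\tau$. Ascending chains of subgroups of bounded rank in $F$ are stationary \cite{Ta}, so all the $U_i$ are equal. This proves the first claim.

It also shows that a positive answer is witnessed by a finitely generated subgroup containing $g$, normalized by $\tau$ and centralized by $k$. A negative answer is witnessed by one value of $j$. We search for both.
\end{proof}

\subsection{Whitehead systems}

Let $\cV,\cV'$ be groupoids on the same finite set of objects, whose vertex groups are free of finite rank. A \emph{Whitehead system} is a finite list of conditions on an isomorphism $\beta:\cV\to\cV'$ and on a vector $\bn$ of integer unknowns, of the following forms.
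\begin{itemize}
\item[(W1)] $\beta(f)=f'$, for given arrows $f,f'$.
\item[(W2)] $\beta(u)=u'$ and $\beta(f)=u'^{\,n}f'$, where $u$ is a loop at the origin of $f$, and $n$ is an unknown.
\item[(W3)] $\beta(\cB)=\cB'$, for given finitely generated subgroupoids.
\item[(W4)] A linear equation in $\bn$, with integer coefficients and constant term.
\end{itemize}

We use the following result. The comparison of the finite actions is in \cite{KLV}, and the equivariant algorithm for subgroups is in \cite{BFHw}.

\begin{thm}\label{thm;BFH}
Let $E,E'$ be free groups of finite rank, each with an outer action of a finite group $\Delta$ and a finite sequence of conjugacy classes of finitely generated subgroups. One can decide whether some $\Delta$-equivariant outer isomorphism $E\to E'$ matches the sequences. One can also compute generators for the group of $\Delta$-equivariant outer automorphisms of $E$ fixing the first sequence.
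\end{thm}

\begin{prop}\label{prop;whitehead}
Let a finite group $\Delta$ act on $\cV$ and $\cV'$, with the same action on objects. One can decide whether a given Whitehead system is satisfied by some $(\beta,\bn)$ with $\beta$ equivariant.
\end{prop}

\begin{proof}
It suffices to compute the set of vectors $\bn$ allowed by (W1)--(W3), and to see that it is empty or a coset of a subgroup. Orbits of components can be treated separately. By equivariance, the conditions on one orbit can be moved to one component. So we assume that $\cV$ is connected, and write its arrows as pairs $[x,y]$ in a free $V$-set $X$, where $V$ is the vertex group. We may assume $V\neq1$, as otherwise there is at most one $\beta$.

Let $N$ be free on $\{c_x,\ x\in X\}$. The group $E=N\rtimes V$ is the free product of $V$ with one cyclic group for each object, and it inherits an outer action of $\Delta$. We claim that isomorphisms $\beta$ correspond bijectively to the outer isomorphisms $E\to E'$ that match the conjugacy classes of $V$, of each $c_x$, and of each $\langle V,c_x\rangle$.

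Indeed, choose a representative sending $V$ to $V'$. It is unique up to conjugation by $V'$. Free factors are malnormal, so it sends $\langle V,c_x\rangle$ onto $\langle V',c_{x'}\rangle$, where $x'$ represents the same object as $x$. The image of $c_x$ therefore lies in $V'c_{x'}^{\pm1}V'$. Being conjugate to $c_{x'}$, it equals $c_{vx'}$ for some $v\in V'$. This proves the claim.

We now express the conditions in $E$, using $H_1(N)=\bbZ[X]$. An arrow $[x,y]$ is determined by the conjugacy class of $\langle c_xc_y^2\rangle$. A connected subgroupoid consists of the arrows between points of a subset $Y\subset X$, with stabilizer $B$ in $V$, and is determined by the conjugacy class of $\langle B, c_y\ (y\in Y)\rangle$. This takes care of (W1) and (W3).

If $u=1$, condition (W2) is of the form (W1). If $u\neq1$, we first impose $\beta(u)=u'$ and $\beta(f^{-1}uf)=f'^{-1}u'f'$. Then $\beta(f)=\rho^{\nu(\beta)}f'$ for an integer $\nu(\beta)$, where $\rho$ generates the centralizer of $u'$, and (W2) becomes a linear relation between $\nu(\beta)$ and $n$.

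Theorem \ref{thm;BFH} shows that the set of admissible $\beta$ is empty, or gives it as a coset of a group with known generators. (The theorem only controls the classes of the $c_x$ up to inversion, but fixing the signs is a finite index condition.) Each $\nu$ is a translate of a homomorphism on this coset, so their joint image is computable.
\end{proof}

\subsection{Marks and reductions}

An arrow is \emph{tame} if it is fixed by the kernel of a homomorphism from a finite index subgroup of $Q$ to $\bbZ$.

\begin{defi}
A \emph{problem} $\cP$ consists of two neat $Q$-groupoids $\cG,\cG'$ and finitely many \emph{marks}. A mark is a triple $(w,w',t)$, where $w,w'$ are arrows of $\cG,\cG'$ and $t\in Q$, such that $t=1$ or $w$ is tame. It has its own integer unknown $n$, and stands for the condition
$$\theta(w)=t^nw'.$$
Given values $\bn$ of the unknowns, a \emph{matching} is an isomorphism $\theta:\cG\to\cG'$ that satisfies all the marks. A \emph{solution} is a $Q$-equivariant matching.
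\end{defi}

Our constructions are made on both sides, and primes refer to $\cG'$. When there are finitely many possibilities for the image of some object under a solution, we \emph{branch}, and treat them all. A branch in which the two sides visibly disagree has no solution, and is dropped without comment. When we shrink $Q$, we replace each $t$ by a power that lies in the subgroup, and branch on the residue of $n$.

Given an epimorphism $\chi:Q\to\bbZ$, one can decide whether $\ker\chi$ fixes $[x,y]$. Write $Q=\langle t,k_1,\dots,k_l\rangle$ with $\chi(t)=1$ and $\chi(k_i)=0$, and put $\tau=s_x(t)$. The condition is that each $s_x(k_i)$ fix all the points $\tau^jy$. Equivalently, it fixes $y$ and commutes with all $\tau^jg\tau^{-j}$, where $g\in F$ is defined by $gy=\tau y$. So Lemma \ref{lem;halforbit} applies.

Thus a witness of tameness can be found by enumeration. Using Lemma \ref{lem;roots} and shrinking $Q$, we may assume that every mark is of one of two kinds. It is \emph{pinned} if $t=1$. It is \emph{sliding} if $w$ and $w'$ both have stabilizer $\ker\chi_w$, for an epimorphism $\chi_w:Q\to\bbZ$ with $\chi_w(t)\neq0$.

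The next definition describes one step of our induction.

\begin{defi}\label{def;reduction}
A \emph{reduction} of $\cP$ consists of the following data, after shrinking $Q$:
\begin{itemize}
\item groupoids $\cG_1,\cG_1'$ obtained from $\cG,\cG'$ by adding base points, with finitely many new marks;
\item $Q$-invariant subgroupoids $\cA\subset\cG_1$ and $\cA'\subset\cG_1'$ which, with the marks that they contain, form a problem $\cP^{\downarrow}$;
\item a Whitehead system $\Sigma$ on $\Fix\cG_1,\Fix\cG_1'$ that includes the condition $\beta(\Fix\cA)=\Fix\cA'$, and whose unknowns include those of all the marks.
\end{itemize}
We require two properties.
\begin{itemize}
\item[(R1)] $\cG_1$ is generated by $\cA$, $\Fix\cG_1$ and the marked arrows.
\item[(R2)] Suppose that $(\beta,\bn)$ satisfies $\Sigma$, and that $\cP^\downarrow$ has a matching for $\bn$ agreeing with $\beta$ on $\Fix\cA$. Then $\cP$ has a matching for $\bn$ agreeing with $\beta$ on $\Fix\cG$.
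\end{itemize}
The reduction \emph{covers} a solution of $\cP$ if that solution extends to an equivariant isomorphism $\cG_1\to\cG_1'$ that sends $\cA$ onto $\cA'$, and satisfies the new marks and $\Sigma$ for some values of the new unknowns. A \emph{chart} is a reduction with $\cA$ empty.
\end{defi}

Note that (R2) does not assert equivariance. It will be recovered at the end, by adding translates of the marks.

\section{Suspensions that split over sections}\label{sec;split}

In this section and the next, $G$ is a neat suspension whose fiber has rank at least $2$.

\subsection{Maximal splittings}

A \emph{$Q$-splitting} is a minimal $G$-tree, with at least one edge, whose edge stabilizers are images of sections. It is a free splitting of $F$. By Lemma \ref{lem;roots}, an elliptic element of $G$ fixes the same edges as its non-trivial powers, hence the same vertices.

A free factor system is \emph{sporadic} if it is the system of vertex groups of a one-edge free splitting. If such a system is $Q$-invariant, neatness implies that the Bass--Serre tree is a $Q$-splitting. An outer automorphism preserving a proper free factor system $\cF$ is \emph{fully irreducible relative to} $\cF$ if none of its non-trivial powers preserves a strictly larger proper free factor system.

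We use the following theorem \cite[Part IV]{HM}. \emph{If a maximal proper $Q$-invariant free factor system $\cF$ is not sporadic, then some $\phi\in Q$ is fully irreducible relative to $\cF$.} Such an element has an attracting lamination that is not carried by $\cF$.

Recall also that Whitehead's algorithm decides whether finitely many elements of a free group are elliptic in a non-trivial free splitting \cite{St}. By Serre's lemma, the same holds for finitely generated subgroups.

\begin{lemma}\label{lem;dichotomy}
One can decide whether $G$ has a $Q$-splitting.
\end{lemma}

\begin{proof}
A $Q$-splitting can be found by enumeration, so we need a certificate of non-existence.

Consider a relative train track map $f$ for some $\phi\in Q$, and an aperiodic exponentially growing stratum, with lamination $\Lambda$. In a tightened iterate of an edge of the stratum, take two occurrences of the same oriented edge of the stratum. The subpath from the origin of the first to the origin of the second is a circuit, which we call a \emph{leaf loop}. Leaf loops can be enumerated, and $\Lambda$ lies in their closure. If $\gamma$ is a leaf loop, then all subpaths of $\phi^k(\gamma)$ of a given length are leaf segments when $k$ is large. So a $\phi$-invariant free factor system carries $\Lambda$ if and only if it carries the leaf loops.

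In a $Q$-splitting, $\phi$ preserves translation lengths. A generic leaf of $\Lambda$ is birecurrent and is a limit of iterates of a conjugacy class, so it crosses no edge. Thus all leaf loops are elliptic.

Suppose that there is no $Q$-splitting. The free factor support of all attracting laminations of elements of $Q$ is $Q$-invariant. It is not proper, since a maximal proper invariant system containing it would contradict the theorem above. Hence some finite set of leaf loops is elliptic in no non-trivial free splitting. This is the certificate.
\end{proof}

If $v$ is a vertex of a $Q$-splitting, $G_v$ is a neat suspension over $Q$, whose fiber $F_v$ has smaller rank. The splitting is \emph{maximal} if no $G_v$ has a $Q$-splitting in which the incident edge groups are elliptic. Refining a non-maximal splitting strictly decreases its free factor system, so a maximal one is reached in finitely many steps.

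\begin{lemma}\label{lem;maximal}
Let $S,S^*$ be $Q$-splittings, with $S$ maximal. Every vertex stabilizer of $S$ is elliptic in $S^*$, and every edge stabilizer of $S^*$ is an edge stabilizer of $S$.
\end{lemma}

\begin{proof}
An edge $e$ of $S$ cuts $\partial F$ into two clopen sets $D_1,D_2$, both invariant under $G_e$. Suppose that $g\in G_e$ is loxodromic in $S^*$. The forward sides of the edges of its axis shrink to a point of $\partial F$, so one of them lies in some $D_i$. By invariance they all do. But their union is the complement of a point, which is absurd. By Serre's lemma, $G_e$ is elliptic in $S^*$.

Suppose that $F_v$ is not elliptic in $S^*$. Its minimal subtree is $G_v$-invariant, and has finitely many $F_v$-orbits of edges. So, for an edge $e^*$ of this subtree, a finite index subgroup of $G_{e^*}$ fixes $v$. Elements and their powers fix the same vertices, hence $G_{e^*}\subset G_v$. The subtree is then a $Q$-splitting of $G_v$, contradicting maximality.

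If $F_v\neq1$, it fixes a unique vertex of $S^*$, and so does $G_v$. If $F_v=1$, then $G_v$ is an edge stabilizer. We get an equivariant map from $S$ onto $S^*$. Each $G_{e^*}$ then contains some $G_e$, and the two are equal as both are images of sections.
\end{proof}

Let $S$ be maximal. Call \emph{factors} the non-trivial groups $F_v$, and \emph{cylinders} the sections whose images are edge stabilizers. Let $\cT$ be the bipartite graph in which a cylinder $s$ is joined to the factors normalized by $s(Q)$. The subtrees of $S$ fixed by the cylinders cover $S$, and two of them meet in at most one vertex, whose stabilizer in $F$ is then non-trivial. So $\cT$ is a tree, and $\cT/F$ is finite. By Lemma \ref{lem;maximal} it does not depend on $S$, and it is preserved by isomorphisms of suspensions.

The stabilizer of a cylinder $s$ is $\Fix(s)\times s(Q)$. Moreover,
\begin{equation}\label{eq;dagger}
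\text{an element of $G$ that fixes two neighbors of a cylinder $s$ belongs to $s(Q)$,}
\end{equation}
because it fixes an edge of $S$ between them. In particular, no non-trivial element of $F$ fixes a segment of length $3$ in $\cT$.

\begin{prop}
If $G$ has a $Q$-splitting, one can compute a maximal one, and hence $\cT$.
\end{prop}

\begin{proof}
We prove at the same time, by induction on the rank, that one can decide whether finitely many given sections are elliptic in some $Q$-splitting. For a cyclic fiber this happens exactly when they coincide. In higher rank, we use Lemma \ref{lem;dichotomy}, and then the induction hypothesis at the vertices, to obtain a maximal splitting. It remains to answer the relative question, knowing $\cT$.

It suffices to consider splittings $S^*$ with one orbit of edges. An edge stabilizer is then a cylinder $s$, and there are finitely many choices for it up to conjugacy. Put $V=\Fix(s)$, and let $Y\subset S^*$ be the subtree fixed by $s(Q)$. By Lemma \ref{lem;maximal}, each factor, and each cylinder not conjugate to $s$, fixes a unique vertex of $S^*$. For the neighbors of $s$, this vertex lies in $Y$. Blow up $s$ equivariantly into $Y$, with these attaching points, and collapse the edges of $\cT$. The resulting tree maps to $S^*$ bijectively on edges, so it is $S^*$.

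Conversely, take any $V$-tree $Y$ with trivial edge stabilizers, and equivariant attaching points. The same construction produces a $Q$-splitting (after passing to the minimal subtree), unless one vertex is fixed by $V$ and equals all the attaching points.

By Serre's lemma, we need finitely many given elements of $G$ to be elliptic. An element $v\,s(q)$ with $v\in V$ is elliptic if and only if $v$ is elliptic in $Y$. An element fixing a vertex of $\cT$ outside the orbit of $s$ is always elliptic. A loxodromic element of $\cT$ becomes elliptic if and only if, whenever its axis crosses a translate of $s$, the two attaching points coincide.

Choose representatives $A_i$ of the $V$-orbits of neighbors of $s$, and add to $V$ a free letter $c_i$ for each. The question is now whether this larger free group has a non-trivial free splitting in which finitely many given subgroups are elliptic. They are the $\langle V\cap A_i,c_i\rangle$, the $\langle v\rangle$ above, and the $\langle c_i,vc_jv^{-1}\rangle$ for the crossings $(A_i,vA_jv^{-1})$. The fixed point of $c_i$ is the attaching point of $A_i$. Whitehead's algorithm answers this question.
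\end{proof}

\subsection{Cutting along the canonical tree}

A point lies \emph{over} a line of $\cT$ if its section is a cylinder of that line.

\begin{lemma}\label{lem;axes}
Let $L\subset\cT$ be the axis of an element $\tau\in G$.
\begin{enumerate}
\item An element preserving $L$ translates it, and its action on the points over $L$ depends only on the signed translation length.
\item Any axis is equal to $L$ or has bounded projection on $L$, and one can decide which.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq;dagger}, an element fixing $L$ pointwise fixes all points over $L$. If $k$ reversed $L$, then $k^2$ would lie in $s(Q)$ for every cylinder $s$ of $L$, and so would $k$ by Lemma \ref{lem;roots}. This is absurd, and the first claim follows.

Let $e$ be a point over $L$, added temporarily if necessary, and define $g\in F$ by $ge=\tau e$. An element that fixes a positive ray of $L$ fixes $\tau^je$ for large $j$. By Lemma \ref{lem;halforbit} it fixes all these points, hence $L$, and this property is decidable. The same holds for negative rays. Now if the axis of $\tau_1$ shares a ray with $L$, then $\tau^a\tau_1^{\pm b}$ fixes a ray of $L$, where $a,b$ are the translation lengths of $\tau_1,\tau$. The second claim follows.
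\end{proof}

\begin{prop}\label{prop;split}
Let $\cP$ be a connected problem of rank at least $2$, whose marks are pinned or sliding. If $G$ has a $Q$-splitting, one can compute finitely many reductions that cover all solutions, and in which the components of $\cA$ have smaller rank.
\end{prop}

\begin{proof}
\emph{Step 1: anchors.} A point $x$ has one of the following types, which can be computed using Serre's lemma and Lemma \ref{lem;axes}. In each case we define a \emph{support}.
\begin{enumerate}
\item[(1)] $s_x$ is a cylinder. This cylinder is the support.
\item[(2)] $s_x$ is not a cylinder, and $s_x(Q)$ fixes a factor. This factor is unique by \eqref{eq;dagger}. It is the support, and we say that $x$ is \emph{located} there.
\item[(3)] $s_x(Q)$ fixes a cylinder $s\neq s_x$, and no factor. Then $s$ is unique, and is the support. We have $s_x(q)=\eta_x(q)s(q)$ for a non-trivial homomorphism $\eta_x:Q\to\Fix(s)$.
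\item[(4)] $s_x(Q)$ fixes no vertex, and preserves a line $L_x$. This line is the support. We orient it by choosing $t_x\in Q$ such that $\tau_x=s_x(t_x)$ is loxodromic.
\item[(5)] $s_x(Q)$ preserves no vertex and no line.
\end{enumerate}
If $L$ is an oriented axis and $Y$ is a vertex or another axis, let $L(Y)$ be the first cylinder of $L$ that does not precede the projection of $Y$. In type (5), choose $t,q\in Q$ such that $s_x(t)$ has an axis $L$ not preserved by $s_x(q)$, and take $L(s_x(q)L)$ as the support. All choices in $Q$ depend only on the base point, and are the same on both sides. Solutions therefore preserve types and supports.

For each base point of type (3), (4) or (5), represented by $x$, add a point $e_x$ whose section is the support of $x$, or a cylinder of $L_x$ in type (4). Extend the notation $F$-equivariantly. In types (3) and (5), any solution extends so that $\theta[x,e_x]=[x',e_{x'}]$. In type (4), there are finitely many cylinders of $L_{x'}$ modulo $\tau_{x'}$. So, after branching, it extends so that
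$$\theta[x,e_x]=t_x^{k_x}[x',e_{x'}]$$
for some integer $k_x$, and this arrow is tame by Lemma \ref{lem;axes}. We add these \emph{anchor marks}.

\smallskip
\emph{Step 2: fixed arrows.} In type (3), the group $\Fix(s_x)$ is the centralizer of $\eta_x(Q)$ in $\Fix(s)$, so it is cyclic. In types (4) and (5), it has no non-trivial elliptic element, since $s_x(Q)$ would preserve the bounded fixed set of such an element. As it preserves an axis, it is cyclic. It is trivial in type (5), as $s_x(Q)$ would otherwise preserve its axis.

Each component of $\Fix\cG$ of these types is thus generated by a loop $u$ and finitely many arrows $[x,y]$. After branching, a solution satisfies $\theta(u)=u'$ and $\theta[x,y]=[x',u'^{\,n}y']$, with a new unknown $n$ for each arrow. We put these conditions in $\Sigma$. We also impose them on $\theta$, along with the marks of $\cP$. Those without an unknown (including all of them when $u=1$) are simply pinned marks.

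\smallskip
\emph{Step 3: moving the conditions to points of types (1) and (2).} We start with an observation. Let $x$ have type (4), and let $e$ lie over $L_x$. Suppose that a condition reads
\begin{equation}\label{eq;line}
\theta[e_x,e]=[\tau_{x'}^{k_x}e_{x'},\,g\,e'],
\end{equation}
where $e'$ lies over $L_{x'}$, and $g$ translates $L_{x'}$ by a linear function of the unknowns. A solution preserves the signed distance between the sections of $e_x$ and $e$, and this is a linear equation. When it holds, $e''=\tau_{x'}^{-k_x}ge'$ is independent of the unknowns, by Lemma \ref{lem;axes}. So we can replace \eqref{eq;line} by this equation and the mark $([e_x,e],[e_{x'},e''],t_x)$, with its unknown set equal to $k_x$. The arrow $[e_x,e]$ is tame, by the same lemma.

Each condition to be treated has the form $\theta[x,y]=[x',hy']$. Here $h=s_{x'}(t)^ns_{y'}(t)^{-n}$ for a mark, and $h=u'^{\,n}$ for a condition of Step 2.

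If $x$ and $y$ have type (4) and $L_x=L_y$, the anchor marks turn the condition into \eqref{eq;line}, with $e=e_y$ and $g=h\tau_{y'}^{k_y}$. A condition of Step 2 in type (3) becomes $\theta[e_x,e_y]=[e_{x'},u'^{\,n}e_{y'}]$, which we record in the form (W2).

There remain the marks $w=[x,y]$ whose ends are not supported on a common line. If $w$ is sliding, let $K=s_x(\ker\chi_w)=s_y(\ker\chi_w)$. We check that neither end then has type (5). The group $K$ fixes the infinitely many points of $s_x(Q)y$, so its centralizer $U$ in $F$ is non-trivial. This centralizer is finitely generated \cite{DV}, and normalized by $s_x(Q)$. If $U$ is elliptic, $s_x(Q)$ preserves its bounded fixed set. Otherwise $s_x(Q)$ preserves its minimal subtree. Either this subtree is a line, or $K$ fixes it pointwise and $s_x(Q)$ acts on it through a cyclic group. In all cases there is an invariant vertex or line.

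Define a point $x^*$ as follows. In types (1) and (2), it is $x$. In types (3) and (5), it is a new point whose section is the support of $x$. In type (4), it is a new point with section $L_x(Y)$, where $Y$ is the support of $y$. Define $y^*$ likewise. These sections are determined by $(x,y)$, and $G$-equivariantly so if the mark is sliding. Hence a solution extends so as to send the $F$-orbit of $(x,x^*,y^*,y)$ to the $t^n$-translate of its primed counterpart.

The mark is now cut into three conditions. Given the anchor mark, the condition on $[x,x^*]$ is equivalent to one on $[e_x,x^*]$. In type (5) the latter is of the form (W1). In type (4) it is of the form \eqref{eq;line}. In type (3) it reads
$$\theta[e_x,x^*]=[e_{x'},\eta_{x'}(t)^nx'^*],$$
and we record it in the form (W2), since solutions send the loop $\eta_x(t)$ at $e_x$ to $\eta_{x'}(t)$. The same applies to $[y^*,y]$.

The middle condition is a mark, provided that $[x^*,y^*]$ is tame when $w$ is sliding. If $x^*$ and $y^*$ have the same section, the arrow is fixed. Otherwise we claim that $K$ fixes $x^*$, and likewise $y^*$. In type (4), $K$ fixes a vertex of $L_x$, and Lemma \ref{lem;axes} applies. In type (3), $K$ fixes the distinct supports of $x^*$ and $y^*$, hence a factor $A$ adjacent to the first. So $\eta_x(\ker\chi_w)\subset A$. If this normal subgroup of $\eta_x(Q)$ were non-trivial, malnormality would give $\eta_x(Q)\subset A$, and $x$ would have type (2). So it is trivial, which proves the claim.

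\smallskip
\emph{Step 4: cutting.} A point \emph{over an edge} $(A,s)$ of $\cT$ is a new point with section $s$, declared to be located at $A$. Add a point over each edge, and a point with section each cylinder, up to the action of $F$. We branch on the correspondence with the orbits in $\cT'$.

For each mark $[x,y]$ produced by Step 3, add points $e_1,\dots,e_l$ over the successive edges of the geodesic between the supports of $x$ and $y$. As before, a solution extends so that the mark is cut into conditions on $[x,e_1],[e_1,e_2],\dots,[e_l,y]$, with the same $t$ and $n$. An element of $G$ fixing $x$ and $y$ lies in $s(Q)$ for every cylinder $s$ of this geodesic, by \eqref{eq;dagger}. So it fixes all the $e_i$, and the pieces of a tame arrow are tame.

Let $\cA$ consist of the arrows between points located at the same factor. Let $\cV\subset\Fix\cG_1$ consist of the arrows between points whose section is the same cylinder. Each piece lies in $\cA$, where we keep it as a mark, or in $\cV$, where we record it in the form (W1). The system $\Sigma$ consists of all the recorded conditions and linear equations, together with $\beta(\Fix\cA)=\Fix\cA'$. By construction, every solution is covered in some branch.

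By Bass--Serre theory, the full subgroupoid of $\cG_1$ on the points of types (1) and (2) is the amalgam of $\cA$ and $\cV$ over $\cA\cap\cV$. Each other base point is attached to it by its anchor. This gives (R1).

For (R2), note that $\cA\cap\cV$ is the union of the components of $\Fix\cA$ whose sections are cylinders. So the given matching of $\cA$ and $\beta|_\cV$ glue to an isomorphism of the amalgams. Extend it using the anchor marks. Reading Steps 4 and 3 backwards, we see that it satisfies the marks of $\cP$ and the conditions of Step 2. It agrees with $\beta$ on $\Fix\cG$, because each component of $\Fix\cG$ lies in $\cV$, lies in $\Fix\cA$, or was treated in Step 2.
\end{proof}

\section{Suspensions that do not split over sections}\label{sec;nosplit}

We now assume that $G$ has no $Q$-splitting.

\subsection{Limit trees}

Some $\phi\in Q$ is fully irreducible relative to a non-sporadic $Q$-invariant free factor system $\cF$. We replace $\phi$ by a power, so that $\phi^{\pm1}$ are rotationless. Each of them has a unique attracting lamination $\Lambda^\pm$ not carried by $\cF$.

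We recall some facts from \cite[Parts III and IV]{HM}. The conjugacy classes not attracted to $\Lambda^+$ are the same as those not attracted to $\Lambda^-$. They are the classes carried by a finite malnormal system $\cN$ of finitely generated subgroups, the \emph{non-attracting system}. It is equal to $\cF$, or is obtained from $\cF$ by adding one $\phi$-invariant class of cyclic subgroups. We call its subgroups \emph{peripheral}. Attraction is uniform, in the following sense \cite[Thm.~H]{HM}.
\begin{itemize}
\item[(A)] Given segments $I^\pm$ of generic leaves of $\Lambda^\pm$, there is $k$ such that, for every line $\ell$ not carried by $\cN$, either $\ell$ contains a translate of $I^-$, or $\phi^k(\ell)$ contains a translate of $I^+$.
\end{itemize}

After shrinking $Q$, we may assume that it fixes each class in $\cN$. Indeed, suppose that $Q$ virtually fixes a conjugacy class not carried by $\cF$. That class is carried by the additional cyclic subgroup, which is then virtually invariant. Otherwise, by \cite[Thm.~2]{GH1}, we can choose $\phi$ with all its periodic classes carried by $\cF$, and then $\cN=\cF$.

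These data can be found by enumeration. The algorithm of \cite{FHalg} constructs a completely split relative train track map realizing a given invariant free factor system. Its filtration is reduced, so it shows whether $\phi$ is relatively fully irreducible. Non-attracting systems are read from such a map, by following the terms of the complete splittings under iteration \cite[Part III, \S1]{HM}.

On the primed side, $\phi$ has finitely many attracting laminations, so there are finitely many computable candidates for $(\theta(\cF),\theta(\cN))$. We branch, and keep the candidates that have the properties above.

Collapse the lower strata in the universal cover of the train track of $\phi$. We obtain a free splitting $S$ with vertex system $\cF$, and a train track map with primitive transition matrix $M$ and expansion factor $\lambda$. Let $T_+$ be the completion of the limit $\mathbb{R}$-tree, and let $\pi:S\to T_+$ be the natural map, which is isometric on legal paths. Arc stabilizers in $F$ are trivial, and each lift $\Phi\in G$ of $\phi$ acts as a homothety of ratio $\lambda$ \cite{GJLL}. We call its fixed point the \emph{center} of $\Phi$. Orbits of $F$ are dense, and the non-trivial point stabilizers are the peripheral subgroups. There are finitely many $F$-orbits of directions at branch points \cite{GaL}. Define $T_-$ in the same way from $\phi^{-1}$, with expansion factor $\mu$. We write $d_\pm$ for the two metrics.

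By bounded cancellation, the distance between the ends of a geodesic of $S$ with $k$ illegal turns drops by $O(k)$ under $\pi$, with a computable constant. So distances between images of vertices, peripheral fixed points and centers can be computed to any precision. Moreover, if $x$ is the center of $\Phi$, $o\in S$ and $g\in F$, then $[o,\Phi^n(g)o]$ has $O(n)$ illegal turns. Hence
\begin{equation}\label{eq;limit}
d_+(x,gx)=\lim_{n\to\infty}\lambda^{-n}d_S(o,\Phi^n(g)o).
\end{equation}

A \emph{tile} of level $n\in\bbZ$ is an arc $\Phi^n\pi(e)$, for $e$ an edge of $S$. Every non-degenerate arc contains a tile. By primitivity, a given tile has a translate in every tile of sufficiently high level.

\begin{lemma}\label{lem;rigid}
An $F$-equivariant bi-Lipschitz bijection from $T_\pm$ to an $\mathbb{R}$-tree with an isometric action of $F$ is a homothety.
\end{lemma}

\begin{proof}
Let $v_n$ be the vector of lengths of the images of the tiles of level $n$. These vectors are positive, and $v_n=Mv_{n-1}$ for all $n\in\bbZ$. So $v_n=\lambda^nv_0$, where $v_0$ is a Perron--Frobenius eigenvector, and all tiles are scaled by the same factor. An arc of the minimal subtree is a finite union of subarcs of tiles, and these are approximated by unions of tiles of low level.
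\end{proof}

A solution identifies $S$ and $S'$ up to equivariant quasi-isometry. By \eqref{eq;limit} and the lemma, the expansion factors agree, and the solution induces homotheties $T_\pm\to T'_\pm$ that send centers to centers.

\subsection{Finitely many pairs, up to a power of $\phi$}

We assume from now on that $\cN$ or $X$ is non-empty. Let $Z$ be the set of peripheral subgroups. If there is none, let $Z$ be one chosen $F$-orbit in $X$ instead. Put $\hZ=Z\cup X$. This is a $G$-set, and pairs of distinct elements have trivial stabilizer in $F$.

Send a peripheral subgroup to its fixed point in $T_\pm$, and a point $x\in X$ to the center of $s_x(\phi)$. We obtain pseudo-metrics $d_\pm$ on $\hZ$, which are metrics on $Z$. Put $d=d_++d_-$. Lifts of $\phi$ multiply $d_+$ by $\lambda$ and $d_-$ by $\mu^{-1}$.

Two lifts of $\phi$ have the same center exactly when they are equal, or differ by an element of a peripheral subgroup that they normalize. It follows that $d_+$ and $d_-$ vanish on the same pairs, and that vanishing is decidable.

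A \emph{similarity} is a bijection $h:\hZ\to\hZ'$ with $h(Z)=Z'$, equivariant for an isomorphism $F\to F'$, that multiplies $d_\pm$ by constants $a_\pm>0$. Its \emph{exponent} is the integer $m$ with $\lambda^m\leq a_+<\lambda^{m+1}$. Every solution is a similarity.

\begin{prop}\label{prop;pairs}
One can compute constants $C,C_1$, and finite sets $\Pi,\Pi'$ of $F$-orbits of pairs in $\hZ,\hZ'$, with the following properties.
\begin{enumerate}
\item The pairs in $\Pi$ are the edges of a connected graph on $\hZ$. Each $x\notin Z$ has exactly one neighbor, which is in $Z$. If $d(x,z)=0$ with $z\in Z$, this neighbor is $z$.
\item A similarity $h$ of exponent $m$ satisfies $C^{-1}\leq\mu^ma_-\leq C$ and $h(\Pi)\subset\phi^m\Pi'$.
\item For $g$ in a given finite subset of $G'$ and $x,y\in\hZ'$, one has $d(gx,gy)\leq C_1d(x,y)+C_1$.
\end{enumerate}
The set $\Pi$ does not depend on the primed side.
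\end{prop}

\begin{proof}
Let $R$ be a Cayley tree of $F$. The \emph{hull} of a peripheral subgroup is its minimal subtree in $R$. The hull of a point of $X$ is a vertex, chosen $F$-equivariantly. Fix equivariant Lipschitz maps $R\to T_\pm$. There is a computable $B$ such that the image of a geodesic stays $B$-close to the arc between its ends (bounded backtracking \cite{BFH97,GJLL}), and the image of the hull of $x$ stays $B$-close to that of $x$. In particular, $d$ is additive along geodesics of $R$, up to a bounded error at each cut.

The \emph{bridge} of a pair is the shortest segment between the two hulls, and is empty if they meet. A segment is \emph{$\Omega$-tight} if it shares no subsegment of length $\Omega$ with a hull. A pair is $\Omega$-tight if its bridge is. We establish three claims, valid on both sides.

\smallskip
\emph{(a) Given $\Omega$ and $D$, one can compute a finite set containing all $F$-orbits of $\Omega$-tight pairs with $d\leq D$.}

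By almost additivity, it suffices to show that the ends of all sufficiently long $\Omega$-tight segments are far apart for $d$. A suitable length is then found by inspection. If this fails, the $\Omega$-tight lines whose images in both trees have diameter at most some constant form a non-empty closed invariant set. This set contains a recurrent line $\ell$, which is not carried by $\cN$. By (A), an iterate of $\ell$ contains a leaf segment whose image in $T_+$ or $T_-$ is very long compared with $B$. By recurrence it contains infinitely many disjoint such segments. So its image is unbounded, a contradiction.

\smallskip
\emph{(b) Given $\epsilon>0$, one can compute $\Omega(\epsilon)$ such that, if the bridge of $(x,y)$ shares a segment of length $\Omega(\epsilon)$ with the hull of $z$, then}
\begin{equation}\label{eq;between}
d(x,z)+d(z,y)\leq d(x,y)+\epsilon.
\end{equation}

Fix $n$. The map $\Phi^n$ is a quasi-isometry of $R$ with computable constants. So, if the overlap is long enough, some geodesic from the hull of $\Phi^nx$ to that of $\Phi^ny$ meets the hull of $\Phi^nz$. Then $\Phi^nz$ is $3B$-close to the arc $[\Phi^nx,\Phi^ny]$ in $T_+$, and $z$ is $3B\lambda^{-n}$-close to $[x,y]$. The same argument with $\Phi^{-n}$ applies to $T_-$.

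\smallskip
\emph{(c) One can compute $\epsilon>0$ such that $d\geq10\epsilon$ on pairs of distinct elements of $Z$.}

We first show that the infimum is positive. If $\cN$ is empty, this follows from (a). Otherwise, take a line joining the boundaries of two distinct peripheral subgroups $x,y$. It is not carried by $\cN$. Its images, and those of its iterates, stay $2B$-close to the corresponding arcs. So (A) gives $k$, independent of the pair, such that $d_-(x,y)\geq1$ or $\lambda^kd_+(x,y)\geq1$.

Using (a), we can therefore find $\epsilon$ such that $d>11\epsilon$ on the $\Omega(\epsilon)$-tight pairs of distinct elements of $Z$. From now on, tight means $\Omega(\epsilon)$-tight. A pair that is not tight is cut by (b) into two pairs with shorter bridges. Repeating this, any pair $(x,y)$ is cut at some number $j$ of elements of $Z$ into $j+1$ tight pairs, of total length at most $d(x,y)+j\epsilon$. This proves (c).

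\smallskip
The same estimate bounds $j$ in terms of $d(x,y)$. So a pair of bounded length is a chain of boundedly many pairs from a computable finite set of orbits. By almost additivity, any pair $(x,y)$ is a chain of at most $d(x,y)+2$ pairs of bounded length. On the primed side, this gives the third point.

We now construct $\Pi$. Call $(x,y)$ \emph{indivisible} if no $z\in Z\setminus\{x,y\}$ satisfies \eqref{eq;between}. If $z$ does satisfy it and $y\in Z$, then $d(x,z)\leq d(x,y)-9\epsilon$.

For $D$ large, the tight pairs of $Z$ of length at most $D$ form a connected graph. List the orbits of tight pairs of $Z$ whose length, computed with error at most $\epsilon$, is at most $D+\epsilon$. Delete those whose ends are joined by a chain of listed pairs of strictly smaller computed length. This is decidable, as it amounts to membership in a coset of a finitely generated subgroup of $F$. The remaining graph is connected, and its pairs are indivisible.

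For $x\notin Z$, cutting does not increase the distance from $x$, so the infimum of $d(x,\cdot)$ on $Z$ can be computed among tight pairs. Join $x$ to an element that realizes it within $3\epsilon$. This pair is also indivisible. This defines $\Pi$, and proves the first point.

Let $h$ be a similarity, and fix distinct $x,y\in Z$. By (c) on the primed side,
$$\lambda^ja_+d_+(x,y)+\mu^{-j}a_-d_-(x,y)\geq10\epsilon'\qquad\text{for all }j\in\bbZ.$$
Take $j=-m-j_0$, with $j_0$ so large that the first term is at most $5\epsilon'$. We get a computable positive lower bound for $\mu^ma_-$. Applying this to $h^{-1}$ gives an upper bound.

Thus the two ratios of $\phi^{-m}h$ lie in a computable interval $[C_2^{-1},C_2]$. The defect in the triangle inequality for $d$ is the sum of the non-negative defects for $d_+$ and $d_-$. So by (b), $\phi^{-m}h$ sends each pair of $\Pi$ to an $\Omega'(\epsilon/C_2)$-tight pair of bounded length. Then (a) provides $\Pi'$.
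\end{proof}

We will also use an effective form of fineness, in the sense of Bowditch \cite{Bo}. A circuit is \emph{simple} if it repeats no vertex and no edge.

\begin{lemma}\label{lem;fine}
In an $F$-invariant graph on $\hZ$ with no loops and finitely many orbits of edges, there are finitely many orbits of simple circuits of a given length, and they can be listed.
\end{lemma}

\begin{proof}
By malnormality, the projection of one hull on another has computably bounded diameter. So the ends of an edge not containing $z$ have boundedly close projections on the hull of $z$. Going around a simple circuit through $z$, we bound the distance between the projections of the two neighbors of $z$. Thus all the hulls of the circuit meet a ball of computable radius, and only finitely many hulls meet a given ball.
\end{proof}

\subsection{The axial case}

We say that the pointed suspension $G$ is \emph{axial} if, after shrinking $Q$, every element of $G$ acts on $\hZ$ as a similarity. The next lemma shows that it is enough to preserve one of the two trees.

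\begin{lemma}\label{lem;axial}
If every element of $G$ is Lipschitz on $(\hZ,d_+)$, then $G$ is axial. The same holds with $d_-$.
\end{lemma}

\begin{proof}
By density and Lemma \ref{lem;rigid}, $G$ acts on $T_+$ by homotheties, and $\hZ\to T_+$ is equivariant. Shrink $Q$ so that it preserves each $F$-orbit of directions at branch points. The stabilizer of such a direction is then the image of a section. A point of $T_+$ with trivial stabilizer in $F$ has finitely many directions. So we may also assume that $s_x(Q)$ fixes a direction at the image of $x\in X$, whenever this image has trivial stabilizer in $F$. Let $K\subset Q$ be the kernel of the ratio of the homotheties.

Let $s$ be a section fixing a direction at a point of $T_+$, and put $\Phi=s(\phi)$. We claim that $s(K)$ fixes pointwise tiles of arbitrarily high level. Choose an arc $J$ in that direction with $\Phi^{-1}J\subset J$. It contains two distinct, coherently oriented translates $J_0$ and $gJ_0$ of some tile, so $J_0$ lies on the axis of $g\in F$.

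Let $k\in s(K)$. It fixes $\Phi^iJ$ pointwise for all $i\ll0$. Since arc stabilizers in $F$ are trivial, $k$ commutes with $\Phi^i(g)$ for these $i$, and hence for all $i$ by Lemma \ref{lem;halforbit}. Being elliptic, $k$ fixes the axes of all these elements, which contain the tiles $\Phi^iJ_0$. This proves the claim.

It follows that any $k\in G$ above $K$ agrees on each tile with a unique element of $F$. For an edge $e$ of $S$, set $ke=ge$, where $g\in F$ agrees with $k$ on $\pi(e)$. We check that this defines an action on $S$.

At a vertex with non-trivial stabilizer the definition is consistent, because such vertices are determined by their images in $T_+$. At a vertex with trivial stabilizer, two edges that form a turn of $\Lambda^+$ lie in a common tile, so they receive the same $g$. These turns connect all the edges at the vertex. Otherwise, blowing up the vertex would show that $\cF$ and $\Lambda^+$ have a proper joint free factor support, contradicting full irreducibility. So the preimage of $K$ acts on $S$ by isometries, and by the claim $s(K)$ fixes a point $o\in S$.

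Let $\sigma\in s(Q)$. For each $n$ we have $\Phi^{-n}\sigma=k_n\sigma\Phi^{-n}$ with $k_n\in s(K)$. Hence, for $g\in F$,
$$d_S\big(o,\Phi^{-n}(\sigma(g))\,o\big)=d_S\big(o,\sigma(\Phi^{-n}(g))\,o\big).$$
Since $\sigma$ preserves $\cF$, it acts as a quasi-isometry on the orbit of $o$. Also, $S$ is equivariantly quasi-isometric to the tree used to define $T_-$. Let $x$ be the center of $\Phi$ in $T_-$. Formula \eqref{eq;limit} for $\phi^{-1}$ now shows that $gx\mapsto\sigma(g)x$ is bi-Lipschitz. So $s(Q)$ acts on $T_-$ by homotheties fixing $x$.

Applied to one direction, this gives an action of $G$ on $T_-$ by homotheties. Applied to the sections $s_x$ above, it shows that $\hZ\to T_-$ is equivariant at the corresponding points. For the other points, $s_x(Q)$ normalizes a peripheral subgroup, and equivariance is clear.
\end{proof}

\subsection{Cutting along the peripheral subgroups}

A point $x\in X$ is \emph{located} at $z\in Z$ if $s_x(Q)$ fixes $z$. Then $d(x,z)=0$, so $z$ is unique, and it can be found by Proposition \ref{prop;pairs}. Let $Z^+$ be the union of $Z$ and of the points located at no element of $Z$. We regard the latter as located at themselves, and we keep only the pairs of $\Pi$ that lie in $Z^+$. They still form a connected graph. An arrow is \emph{local} if its ends have the same location.

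If $\Fix(s_x)\neq1$, it fixes the center of $s_x(\phi)$, so it lies in a peripheral subgroup, at which $x$ is located. Consequently, a non-local fixed arrow is the only fixed arrow between its two objects, and its image under a solution is known. We add these finitely many arrows as pinned marks.

\begin{lemma}\label{lem;tie}
Let $(w,w',t)$ be a non-local mark, with unknown $n$, and let $m$ be the exponent of a solution.
\begin{enumerate}
\item If the mark is pinned and $d(w)>0$, one can bound $|m|$.
\item If the mark is sliding, then $d_+$ is positive on some $Q$-translate of $w$, we have $\chi_w(\phi)\neq0$, and one can bound $|n\chi_w(t)-m\chi_w(\phi)|$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the first case, $a_+=d_+(w')/d_+(w)$.

In the second case, write $w=[x,y]$. The orbit $s_x(Q)y$ consists of distinct points $g_iy$, with $g_i\in F$ and $i\in\chi_w(Q)=\bbZ$. Put $w_i=[x,g_iy]$. Suppose that all the $d_+(w_i)$ vanish. Then the non-trivial group generated by the $g_ig_j^{-1}$ fixes the image of $x$, so it lies in a peripheral subgroup $z$. This group is normalized by $s_x(Q)$, and contains the elements $s_x(q)s_y(q)^{-1}$. So $x$ and $y$ are both located at $z$, a contradiction.

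We can thus find $i$ with $d_+(w_i)>0$. Put $b=\chi_w(\phi)$. On both sides $d_+(w_{j+b})=\lambda d_+(w_j)$, so $b\neq0$. If $N=n\chi_w(t)-mb$, then
$$d_+(w_i)\leq d_+(w'_{i+N})<\lambda\,d_+(w_i).$$
On each residue class modulo $b$, the sequence $d_+(w'_j)$ is zero or geometric, and we can decide which. This bounds $N$.
\end{proof}

\begin{lemma}\label{lem;frames}
After shrinking $Q$, one can compute $t\in Q$ and add, for each orbit of pairs in $\Pi$, a point located at each end that lies in $Z$, so that the following holds. Let $W$ consist of the resulting arrows along the pairs of $\Pi$, and of the non-local marked arrows.
\begin{enumerate}
\item After branching, there are arrows $w''$, for $w\in W$, such that every solution extends with $\theta(w)=t^{m}w''$ for all $w\in W$ and a single integer $m$. Given these conditions, the non-local marks are equivalent to linear equations in the unknowns.
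\item Either $t=1$, or $W$ is fixed by the kernel of a homomorphism $\chi:Q\to\bbZ$.
\end{enumerate}
\end{lemma}

\begin{proof}
We run two procedures in parallel.

\smallskip
\emph{The first procedure looks for a bound on the exponent.} It stops at once if Lemma \ref{lem;tie}(1) applies. Otherwise, take $C_1$ from Proposition \ref{prop;pairs}, for lifts of a basis of $Q$ and their inverses. If a solution has ratios $a_\pm$, and $g\in G$ lies above one of these elements of $Q$, then for all $x,y\in\hZ$,
$$a_+d_+(gx,gy)+a_-d_-(gx,gy)\leq C_1\big(a_+d_+(x,y)+a_-d_-(x,y)\big)+C_1.$$
As the exponent tends to $+\infty$, we have $a_+\to\infty$ and $a_-\to0$ at computable rates. So a triple with $d_+(gx,gy)>C_1d_+(x,y)$ bounds the exponent from above. Likewise a triple with $d_-(gx,gy)>C_1d_-(x,y)$ bounds it from below. The procedure searches for both. By Lemma \ref{lem;axial}, it stops if $G$ is not axial.

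Suppose that it stops. We take $t=1$. Each pair of $\Pi$ has a computable finite set of possible images, and so does each of its $Q$-translates. Let $(z,y)$ be such a pair, with $z\in Z$. Call two elements of $Z^+\setminus\{z\}$ equivalent if they are joined by a path that avoids $z$, made of $G$-translates of pairs of $\Pi$. Each class contains a $\Pi$-neighbor of $z$, so there are finitely many classes modulo the stabilizer of $z$ in $F$. The subgroup of $G_z$ preserving the class of $y$ therefore has finite index image in $Q$.

Shrinking $Q$, we find by enumeration a section $s$ fixing $z$, together with paths from $y$ to $s(q)y$ avoiding $z$, for $q$ in a basis. The new point $e$ has section $s$. Unless $s(q)y=y$, the elements $z,y,s(q)y$ lie on a known simple circuit. By Lemma \ref{lem;fine}, once $\theta(z,y)$ is chosen there are finitely many possibilities for $\theta(s(q)y)$. Each of them determines $\theta(s(q))$, because pairs have trivial stabilizer in $F'$. After branching, we therefore know the $F'$-orbit of $\theta(z,y,e)$. Doing this at both ends, we know the image of the arrow along the pair. The non-local marks are handled by Lemma \ref{lem;tie}.

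\smallskip
\emph{The second procedure looks for a certificate.} This consists of a finite index subgroup $Q_0$, a homomorphism $\chi:Q_0\to\bbZ$, a positive power $t$ of $\phi$ with $\chi(t)=1$, and sections over $Q_0$ for the new points, such that:
\begin{itemize}
\item[(i)] for the point $e$ located at the end $z$ of $(z,y)$, we have $d_+(z,y)>0$, and $s_e(t)$ fixes the direction at $z$ toward $y$ in $T_+$;
\item[(ii)] for each pair of $\Pi'$ of positive length, and each of its ends in $Z'$, some lift of $t$ fixes the corresponding direction in $T'_+$;
\item[(iii)] $\ker\chi$ fixes all arrows of $W$, and $Q_0$ fixes the non-local pinned ones.
\end{itemize}
Equality of two directions means that a Gromov product is positive. So a certificate is found if one exists.

We show that one exists if $G$ is axial and Lemma \ref{lem;tie}(1) does not apply. Apply Proposition \ref{prop;pairs} with $G'=G$. Up to powers of $\phi$, the elements of $Q$ send a given pair of $\Pi$ into a finite set of orbits. So their ratios on $T_+$ form a discrete group, and the kernel $K$ of the ratio has finite orbits on $\Pi$. Shrink $Q$ so that it preserves each $F$-orbit of directions at elements of $Z$. Then take $Q_0=\langle K,t\rangle$ and $\ker\chi=K$, with $t$ a power of $\phi$ satisfying (ii).

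A point with the same image as some $z\in Z$ is located at $z$, so the pairs of $\Pi$ have positive length. We let $s_e(Q_0)$ be the stabilizer of the direction in (i). If $k\in K$, a lift of some power of $k$ fixes the pair, hence the directions at its ends. So this power fixes the arrow along the pair, and so does $k$ by Lemma \ref{lem;roots}.

A non-local pinned arrow has length $0$. The common image of its ends has trivial stabilizer in $F$, so their sections agree, and the arrow is fixed. Finally, let $w$ be non-local and sliding. The group $K$ preserves $d_+$, and the sequence $d_+(w_i)$ is not periodic by Lemma \ref{lem;tie}. Hence $\chi_w(K)=0$. This proves (iii). Thus at least one procedure stops.

Suppose that a certificate is found, and shrink $Q$ to $Q_0$. Branch on the residue of the exponent, and let $m$ now count powers of $t$. After further branching, a solution sends the orbit of each pair $(z,y)$ of $\Pi$ to the $t^m$-translate of the orbit of a known pair $(z',y')$. Let $\tau'$ be the lift of $t$ fixing the direction at $z'$ toward $y'$. It exists by (ii), and can be found.

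Normalize $\theta$ by an element of $F'$ so that $\theta(z,y)=(z',\tau'^{\,m}y')$. By (i), $\theta(s_e(t))=\tau'$. By (iii), $s_e(\ker\chi)$ fixes $y$, hence all the $s_e(t)^iy$. So, for $k\in\ker\chi$, the element $\theta(s_e(k))$ is the unique lift of $k$ fixing $z'$ and $y'$. The section $\theta\circ s_e$ is therefore computable, and independent of $m$. Give this section to $e'$, and set $\theta(e)=e'$. Then $\theta(z,y,e)=\tau'^{\,m}(z',y',e')$. Doing this at both ends gives $\theta(w)=t^mw''$ for the arrow $w$ along the pair.

The non-local pinned marks have this form, since their arrows are fixed. For a non-local sliding mark, $Q$ acts on the orbit of $w'$ through $\chi_w$. Lemma \ref{lem;tie}(2) then gives finitely many choices for $w''$, each with one linear equation between $n$ and $m$.
\end{proof}

\begin{prop}\label{prop;nosplit}
The conclusion of Proposition \ref{prop;split} also holds if $G$ has no $Q$-splitting.
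\end{prop}

\begin{proof}
Add the points given by Lemma \ref{lem;frames}, and the marks $(w,w'',t)$ for $w\in W$, all with unknown $m$. Let $\cA$ be the groupoid of local arrows. Its vertex groups are trivial, cyclic, or proper free factors of $F$.

The arrows of $W$ define a connected $F$-graph on $Z^+$, possibly with multiple edges: each pair of points representing an arrow joins their locations. A simple circuit gives a relation
$$w_1^{\pm1}a_1\,w_2^{\pm1}a_2\cdots w_l^{\pm1}a_l=1,\qquad w_i\in W,\ a_i\in\cA.$$
Call the $a_i$ the \emph{corners} of the circuit. Since the graph is connected, $\cA$ and $W$ generate $\cG_1$, which is (R1). Every closed path decomposes into simple circuits and backtracks, so these relations present $\cG_1$ relative to $\cA$. As $\cG_1$ is finitely presented and $\cA$ is finitely generated, the circuits up to some length $l_0$ suffice. Such an $l_0$ can be found by enumeration.

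The arrows $w''$ define a graph on the primed side, which we may assume connected. We choose $l_0$ that suits both sides. A solution sends the first graph to the $t^m$-translate of the second. By Lemma \ref{lem;fine}, we can branch on the induced bijection between orbits of based oriented simple circuits of length at most $l_0$. In each branch, it satisfies $\theta(a)=t^ma'$ for corresponding corners $a,a'$.

These conditions are marks. Indeed, if $t\neq1$, then $\ker\chi$ fixes $W$, so it permutes the finite set of corners. By Lemma \ref{lem;roots} it fixes them, and they are tame.

The system $\Sigma$ consists of the linear equations, the condition $\beta(\Fix\cA)=\Fix\cA'$, and conditions (W1) for the non-local arrows of $\Fix\cG$. Every solution is covered in some branch.

To check (R2), take a matching of $\cP^\downarrow$. The groupoid $\cG'_1$ is presented relative to $\cA'$ by the arrows $t^mw''$ and the $t^m$-translates of the circuits. The matching, together with $w\mapsto t^mw''$, takes one presentation to the other, so it extends to an isomorphism. This isomorphism satisfies the local marks by assumption, and the others by the linear equations. It agrees with $\beta$ on $\Fix\cG$, since a fixed arrow is local or pinned.
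\end{proof}

\section{Simultaneous conjugacy}\label{sec;conj}

\begin{prop}\label{prop;charts}
Given a problem, one can compute finitely many charts that cover all its solutions.
\end{prop}

\begin{proof}
We argue by induction on the maximal rank of a component. Charts for the components combine, after shrinking $Q$, so we may assume that $\cG$ is connected. In rank $0$, all arrows are fixed, and the empty system gives a chart.

In rank $1$, let $F=\langle u\rangle$, and branch on $u'=\theta(u)$. Choose points $x_0,\dots,x_l$ representing the objects. An isomorphism is given by integers $k_i$ such that $\theta[x_0,x_i]=[x'_0,u'^{\,k_i}x'_i]$. By neatness $u'$ is central in $G'$, so each mark is a linear equation in the $k_i$ and its unknown. The restriction of $\theta$ to $\Fix\cG$ is described by conditions (W2) and linear equations. If $[x_0,x_i]$ is not fixed, it is tame, and it is moved by some $t\in Q$. It becomes a marked arrow after branching on a residue of $k_i$. This gives the charts.

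In higher rank, apply Proposition \ref{prop;split} or \ref{prop;nosplit}. For each reduction, shrink $Q$ so that $\cP^\downarrow$ is neat, and apply the induction hypothesis to it. Consider a chart of $\cP^\downarrow$, on an enlargement $\cA_1$ of $\cA$. Add its base points and marks to $\cG_1$. Take the union of the two Whitehead systems, with the further condition $\beta(\Fix\cA_1)=\Fix\cA'_1$. Properties (R1) and (R2) compose, so this is a chart of $\cP$. These charts cover all solutions.
\end{proof}

An outer action comes without a base point, so we need to find a first one.

\begin{lemma}\label{lem;first}
Let $G,G'$ be suspensions over $Q$, with fibers of rank at least $2$. One can either decide whether they are isomorphic, or compute a section $s$ of $G$ and finitely many sections $s'_i$ of $G'$, over a finite index subgroup of $Q$, such that every isomorphism sends $s$ to an $F'$-conjugate of some $s_i'$.
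\end{lemma}

\begin{proof}
Pass to a finite index subgroup over which both suspensions are neat. If there is a splitting over sections, take a cylinder for $s$, and representatives of the cylinders of $G'$ for the $s'_i$. If there is none and $\cN$ is non-empty, use Lemma \ref{lem;frames}, with $X$ empty.

In the remaining case, some $\phi\in Q$ is fully irreducible and atoroidal, and we decide the question for the original group $Q$. We may assume that $\phi$ has the same properties on the primed side. Its two suspensions over $\bbZ$ are rigid hyperbolic groups, so their isomorphisms can be listed up to conjugacy (\cite{Sel}, \cite[Coro.~3.5]{DGu}; see \cite{D}). The outer automorphisms conjugating one action of $\phi$ to the other thus form finitely many known cosets of $\langle\phi\rangle$. For each coset, we must decide whether some $m$ satisfies
$$\psi_i\phi^m=\phi^m\phi_i\quad\text{for all }i,$$
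where $\phi_i,\psi_i\in\Out(F)$ are given.

The laminations $\Lambda^\pm$ are minimal, and their stabilizers are virtually cyclic, with a power of $\phi$ in the center \cite[\S2]{BFH97}. So if all the $\psi_i$ preserve $\Lambda^+$, or all preserve $\Lambda^-$, we can find a power of $\phi$ that commutes with them. Finitely many values of $m$ then need to be tested.

Suppose that $\psi_i\Lambda^+\neq\Lambda^+$. Some segment of $\Lambda^+$ does not occur in $\psi_i\Lambda^+$. By (A) for $\phi^{-1}$, and recurrence, the leaves of $\psi_i\Lambda^+$ have unbounded image in $T_-$. Using bounded cancellation and bounded backtracking, we can then find a segment $I$ of $\Lambda^+$ such that $\psi_i$ sends each cyclic word containing $I$ to an element of translation length at least $1$ in $T_-$. If $\gamma$ is a legal loop, $\phi^m(\gamma)$ contains $I$ for all $m$ beyond a computable bound. But the translation length of $\phi^m\phi_i(\gamma)$ in $T_-$ is $\mu^{-m}$ times a known constant. This bounds $m$ from above. In the same way, an element $\psi_j$ that moves $\Lambda^-$ bounds $m$ from below.

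We run the search for a commuting power and the search for these bounds in parallel.
\end{proof}

\begin{thm}\label{thm;main}
The simultaneous conjugacy problem is decidable in $\Out(F)$ and in $\Aut(F)$, uniformly in the rank of $F$ and the length of the tuples.
\end{thm}

\begin{proof}
We may assume that the rank is at least $2$. Let $G,G'$ be the suspensions of the two tuples. In this proof, $Q$ always denotes the original free group of rank $r$. Its finite index subgroups $Q_i$ are chosen normal, and such that both suspensions are neat over them.

A section $s$ over $Q_i$ defines a $G$-set $G/s(Q_i)$, whose $F$-orbits are indexed by $Q/Q_i$. Such $G$-sets give a $Q_i$-groupoid on which all of $Q$ acts, now permuting the objects. If an isomorphism of suspensions over $Q$ sends $s$ to $s'$, it extends equivariantly to $G/s(Q_i)\to G'/s'(Q_i)$. We call \emph{saturation} the replacement of each new base point by this $G$-set.

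For tuples in $\Aut(F)$, we are given one section over $Q$ on each side. For tuples in $\Out(F)$, we apply Lemma \ref{lem;first}, branch, and saturate. In both cases we obtain connected groupoids $\cG,\cG'$, and we must decide whether there is a $Q$-equivariant isomorphism between them. We use Proposition \ref{prop;charts} twice.

First, apply it to $\cG,\cG'$ with no marks, over a finite index subgroup of $Q$. Branch on the charts. Each is defined over some $Q_1$, and we saturate its new base points to obtain groupoids $\widetilde\cG,\widetilde\cG'$. A $Q$-equivariant isomorphism $\cG\to\cG'$ extends to one of these pairs, and satisfies the marks of the corresponding chart. If it satisfies $(w,w',t)$, then for every $q\in Q$ it also satisfies the translated mark
$$(qw,\ qw',\ qtq^{-1}),$$
with the same value of the unknown.

Let $W$ be the set of translates of the marked arrows by a transversal of $Q/Q_1$. Every translate of the groupoid of the chart contains $\cG$, so these translates generate $\widetilde\cG$. By (R1), $\widetilde\cG$ is then generated by $W$ and the groupoid $\Fix\widetilde\cG$ of $Q_1$-fixed arrows. Let $\widetilde\cP$ be the problem over $Q_1$ whose marks are those on $W$, together with their translates by a basis of $Q$.

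Second, apply Proposition \ref{prop;charts} to $\widetilde\cP$. Consider one of its charts, defined over some $Q_2$, and saturate it. The finite group $\Delta=Q/Q_2$ acts on the resulting groupoids of $Q_2$-fixed arrows. On these groupoids, consider the Whitehead system of the chart, together with the equations saying that translated marks have equal unknowns. By Proposition \ref{prop;whitehead}, we can decide whether it is satisfied by some $(\beta,\bn)$ with $\beta$ equivariant under $\Delta$. The algorithm answers yes exactly when this happens in some branch.

If a $Q$-equivariant isomorphism $\cG\to\cG'$ exists, it extends to a saturated chart at each of the two stages. Its restriction to the fixed arrows provides $\beta$.

Conversely, let $(\beta,\bn)$ be given. By (R2), $\widetilde\cP$ has a matching $\theta$ for $\bn$ that agrees with $\beta$ on $\Fix\widetilde\cG$. Let $q$ be in the basis of $Q$. The equality $\theta(qa)=q\,\theta(a)$ holds for $a\in\Fix\widetilde\cG$, because $\beta$ is equivariant. It holds for $a\in W$, because
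$$\theta(qa)=(qtq^{-1})^nqa'=q\,t^na'=q\,\theta(a).$$
These arrows generate $\widetilde\cG$. So $\theta$ is $Q$-equivariant, and so is its restriction to $\cG$.
\end{proof}

When a conjugator exists, it can be found by enumeration. An extension with non-abelian free kernel is determined by its outer action, so we also obtain the following.

\begin{coro}
Let $\Gamma$ be a finitely generated group. Given two extensions of $\Gamma$ with non-abelian free kernels of finite rank, described by the outer actions of the generators of $\Gamma$, one can decide whether some isomorphism between them induces the identity on $\Gamma$.
\end{coro}

\end{document}
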